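\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{exa}[theorem]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Eu}{\mathrm{Eu}}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\ov}{\overline}

\begin{document}

\title[The converse of the second isotopy lemma]{The $A_f$ condition and the converse of Thom's second isotopy lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the converse of Thom's second isotopy lemma for complex analytic maps. A Whitney stratified map satisfies Thom's $A_f$ condition if and only if it is topologically trivial along the strata of its fibers, and if and only if it has Milnor fibrations. For maps with smooth general fibers we also obtain a numerical criterion for Thom regularity at a single point.
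\end{abstract}

\maketitle

\section{Introduction}

Our questions are local on the source, so we fix an open set $U\subset\C^m$, a closed reduced analytic subset $X$ of $U$, and a holomorphic map $f\colon U\to\C^p$. For $A\subset U$ and $t\in\C^p$ put $A_t:=A\cap f^{-1}(t)$. Let $Z\subset X$ be a complex submanifold, with analytic closure and boundary, on which $f$ has constant rank. Its {\it relative conormal space} $T^*_f(Z)$ is the closure in $T^*U$ of the set of pairs $(x,\xi)$ where $x\in Z$ and $\xi$ vanishes on the tangent space of $Z_{f(x)}$. If $Y$ is a second such manifold, the {\it $A_f$ condition} holds for $(Z,Y)$ when every covector of $T_f^*(Z)$ based at a point $y\in Y$ vanishes on the tangent space of $Y_{f(y)}$. A {\it Thom map} is a Whitney stratified map for which $A_f$ holds for all pairs of strata.

Thom \cite{Thom} introduced this condition for the sake of its topological consequences. By his second isotopy lemma, a Thom map is locally trivial along strata \cite{Mather, GWPL}. It has Milnor fibrations \cite{Le, Sab83}, and if it is proper, it is triangulable \cite{Shiota}.

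For functions the condition is well understood. Hironaka \cite{Hironaka} showed that $A_f$ stratifications exist. Parusi\'nski \cite{Par} and Brian\c{c}on, Maisonobe and Merle \cite{BMM} showed that $A_f$ follows from the Whitney conditions, and Massey \cite{Massey} characterized it by vanishing cycles. Gaffney and Rangachev \cite{GR} described the fiber of the relative conormal space over a point. They deduced $A_f$ from a bound on its dimension, together with a hypothesis that controls its small components.

For $p\geq 2$ the Whitney conditions no longer suffice, and Milnor fibrations need not exist. The part of $T_f^*(Z)$ over a fiber of $f$ may have dimension greater than $m$, and then we say that $Z$ {\it blows up}. The absence of blowing up, and conditions that imply it, have been used to construct Milnor fibrations and nearby cycles \cite{HMS, Sab83, Liao, Hof}. For real maps it is known that Milnor fibrations can exist without Thom regularity \cite{PT, ART}. It is natural to ask whether, for complex maps, the topology forces the $A_f$ condition.

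We show that it does. Thm.\ \ref{main}, the main result of the paper, says that for a Whitney stratified map with target of any dimension the following are equivalent: the $A_f$ condition; the absence of blowing up; the existence of Milnor fibrations; the local constancy of the Euler characteristics of nearby fibers; triviality along the strata of the fibers; and the countability of the set of local topological types in each fiber. So the second isotopy lemma has a converse, and so does Shiota's triangulation theorem when the triangulation respects the strata. Since functions never blow up, the theorem contains the implication from the Whitney conditions to $A_f$ proved in \cite{Par, BMM}.

Thm.\ \ref{milnor} needs no stratification. A map with smooth general fibers has Milnor fibrations at all points of a fiber if and only if it is Thom regular along that fiber, and this property is a topological invariant. A Milnor fibration at one point is not enough. However, Thm.\ \ref{sections} shows that Thom regularity near a point is decided by the Euler characteristics of the nearby fibers of the general plane sections through that point. The model here is the use of plane sections by Teissier \cite{Teissier}, and by L\^e and Teissier \cite{LT} in their converse to the Thom--Mather theorem for spaces.

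Our main tool is Sabbah's specialization formula for conormal cycles over a disc \cite{Sab85}. We apply it along all arcs in the target. The resulting Lagrangian varieties cover the relative conormal space over a fiber, so no small components have to be treated separately. The idea of deducing $A_f$ from the constancy of nearby cycles along Whitney strata comes from \cite{BMM}. Our numerical condition is a generic form of the local Euler condition of Fulton and MacPherson \cite{FM}, which Sabbah related to families of conormal cycles \cite{Sab86}. The step from that condition to the absence of blowing up is close to his work. We do not address the strict condition $W_f$.

\section{Relative conormal spaces along arcs}\label{arcs}

We begin with a setting that covers both of our applications. Let $V\subset U$ be a closed equidimensional analytic set. Let $T\subset\C^p$ be a connected complex submanifold, with analytic closure and boundary, such that $f(V)\subset\ov T$. Let $\Sigma\subset V$ be a closed nowhere dense analytic subset. Assume that $T\cap f(\Sigma)$ has measure zero in $T$, and that $V-\Sigma$ has a Whitney stratification whose strata are mapped submersively into $T$.

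Write $T_f^*:=T_f^*(V_\sm-\Sigma)$. It has pure dimension $m+\dim T$. For $s\in\ov T$ denote by $\Lambda_s$ the part of $T_f^*$ over $V_s$. Denote by $B_\epsilon(x)$ the closed ball of radius $\epsilon$ about $x$, and by $\Eu_W$ the local Euler obstruction of an analytic set $W$.

An {\it arc at $s$} is a holomorphic germ $\gamma\colon(\C,0)\to(\ov T,s)$ with $\gamma(\tau)\in T$ for $\tau\ne0$. It may be constant. It is {\it good} on an open set $U'\subset U$ if $V_{\gamma(\tau)}$ misses $\Sigma\cap U'$ for all small $\tau\neq0$. Since $f(\Sigma)$ need not lie in a proper analytic subset of $T$, the existence of good arcs requires an argument.

\begin{lemma}\label{selection}
Let $U'$ be relatively compact in $U$. Let $A$ be an analytic set and $A^\circ\subset A_\sm$ a dense open subset with analytic complement. Let $q\colon A\to\ov T$ be holomorphic and map $A^\circ$ submersively into $T$. Then for each $a\in A$ there is a holomorphic germ $c\colon(\C,0)\to(A,a)$ such that $c(\tau)\in A^\circ$ for $\tau\ne0$ and $q\circ c$ is good on $U'$.
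\end{lemma}

\begin{proof}
Choose a compact subanalytic set $B\subset U$ whose interior contains the closure of $U'$. The set $\Delta:=f(\Sigma\cap B)\cup(\ov T-T)$ is closed, subanalytic and nowhere dense in $\ov T$. Hence $A^\circ-q^{-1}(\Delta)$ is subanalytic and dense in $A$. By curve selection there is a real analytic germ $c$ with $c(0)=a$ and $c(r)$ in this set for $r>0$. Extend $c$ holomorphically. By the identity theorem $c$ lies in $A$, and $c(\tau)\in A^\circ$ for small $\tau\neq 0$.

Suppose $\gamma:=q\circ c$ is not good on $U'$. Then the analytic set
$$\{(z,\tau)\in\Sigma\times\C: f(z)=\gamma(\tau)\}$$
has points with $\tau\ne0$ that accumulate at some $(x,0)$ with $x$ interior to $B$. So $\tau$ is nonconstant, hence open, on a local irreducible component at $(x,0)$. Then $\gamma(r)\in f(\Sigma\cap B)$ for small $r>0$, which is a contradiction.
\end{proof}

Let $\gamma$ be an arc at $s$ that is good on $U'$. Denote by $\Lambda_\gamma\subset T^*U'$ the set of limits, as $\tau\to0$, of covectors conormal to the manifolds $(V_\sm-\Sigma)_{\gamma(\tau)}$. For a closed analytic set $W\subset V$ and $x\in V_s\cap U'$ put
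$$\psi_\gamma(1_W)(x):=\chi\big(B_\epsilon(x)\cap W_{\gamma(\tau)}\big),\qquad 0<|\tau|\ll\epsilon\ll1 .$$
This is the Euler characteristic of the Milnor fiber of the function $\tau$ on the space $\{(z,\tau)\in W\times\C:f(z)=\gamma(\tau)\}$. Extend $\psi_\gamma$ linearly to constructible functions. We use the following result (see Sct.\ 4 in \cite{Sab85}, and also \cite{Kennedy, BMM}).

\begin{theorem}[Sabbah]\label{sabbah}
Let $\mathcal V$ be a closed equidimensional analytic subset of the product of $U'$ with a disc, with no component in $\tau=0$. The limit as $\tau\to0$ of the conormal spaces of its fibers is a locally finite union of conormal spaces $T^*_{W_i}U'$ of distinct irreducible sets $W_i$. The Euler characteristic of the Milnor fibers of $\tau$, weighted by $\Eu_{\mathcal V}$, is the function $\sum n_i\Eu_{W_i}$, where $|n_i|\geq1$ is the multiplicity of $T^*_{W_i}U'$ in the limit cycle.
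\end{theorem}

Apply this to the closure $\mathcal V$ of $\{(z,\tau)\in V\times\C:\tau\ne0,\ f(z)=\gamma(\tau)\}$ over $U'$. Off $\tau=0$ this set is a transversal section of a Whitney stratification of $(V-\Sigma)\times\C$. So it is equidimensional and its Euler obstruction is that of $V$ (cf.\ Lemma 1.1 in \cite{PP}). We get
\begin{equation}\label{spec}
\Lambda_\gamma=\bigcup T^*_{W_i}U',\qquad \psi_\gamma(\Eu_V)=\sum n_i\Eu_{W_i},\qquad n_i\neq0 .
\end{equation}
Euler obstructions of distinct irreducible sets are linearly independent. Thus over any open set the function $\psi_\gamma(\Eu_V)$ determines $\Lambda_\gamma$.

\begin{prop}\label{cover}
Let $U'$ be relatively compact in $U$, and let $\gamma$ run over the arcs at $s$ that are good on $U'$.
\begin{itemize}
\item[(i)] Over $U'$ we have $\Lambda_s=\bigcup_\gamma\Lambda_\gamma$.
\item[(ii)] If the functions $\psi_\gamma(\Eu_V)$ have only countably many restrictions to an open set $U''\subset U'$, then $\dim\Lambda_s\le m$ over $U''$.
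\item[(iii)] If $\dim\Lambda_s\le m$, then $\Lambda_s$ is a locally finite union of conormal spaces.
\end{itemize}
\end{prop}

\begin{proof}
Clearly $\Lambda_\gamma\subset\Lambda_s$. Conversely, apply Lemma \ref{selection} to $A=T_f^*$, with $A^\circ$ its part over $V_\sm-\Sigma$ and $q(x,\xi)=f(x)$. Then $a=c(0)$ lies in $\Lambda_{q\circ c}$. This proves (i). In (ii) the set $\Lambda_s$ is, over $U''$, a countable union of analytic sets of dimension $m$.

Consider (iii). Take a point on just one irreducible component of $\Lambda_s$. By (i), near that point the component contains a piece of some $\Lambda_\gamma$. So it has dimension $m$ and is conic Lagrangian. Hence it is a conormal space.
\end{proof}

\begin{exa}
Consider L\^e's example $f(x,y,z)=(x^2-y^2z,\,y)$. Over the arc $\gamma(\tau)=(-c\tau^2,\tau)$ the fibers are the curves $x^2=\tau^2(z-c)$. The function $\psi_\gamma(1)$ is $2$ on the $z$-axis, except at $z=c$ where it is $1$. So $\Lambda_\gamma$ is the union of the conormal space of the axis and the cotangent space at $(0,0,c)$. As $c$ varies these fill a set of dimension $4$.
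\end{exa}

We need two more lemmas. Write $\ov{z-x}$ for the covector $\sum\ov{(z_i-x_i)}\,dz_i$. A complex manifold is transversal at $z$ to the sphere centered at $x$ exactly when $\ov{z-x}$ is not conormal to it.

\begin{lemma}\label{spheres}
Let $x\in V_s$ and suppose $\dim\Lambda_s\le m$. There is $\epsilon_0>0$ such that $(z,\ov{z-x})\notin\Lambda_s$ for $0<|z-x|\le\epsilon_0$. Given $0<\epsilon'\le\epsilon\le\epsilon_0$, for all $t$ close to $s$ the manifold $(V_\sm-\Sigma)_t$ is transversal to the spheres about $x$ with radius in $[\epsilon',\epsilon]$.

Without the bound on $\dim\Lambda_s$, the same holds for $\Lambda_\gamma$ and $t=\gamma(\tau)$, where $\gamma$ is any arc good near $x$ and $\epsilon_0$ depends on $\gamma$.
\end{lemma}

\begin{proof}
By Prop.\ \ref{cover} (iii), or by (\ref{spec}), the set in question is a union of conormal spaces $T^*_{W}U$. Choose a Whitney stratification in which each $W$ is a union of strata. By Whitney A the set lies in the union of the conormal bundles of the strata, and small spheres are transversal to the strata. The statement about nearby fibers follows by compactness.
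\end{proof}

Say that two points $x,x'$ of a fiber $X_s$ have the same {\it type} if there is a germ of a homeomorphism $h\colon(X,x)\to(X,x')$ with $f\circ h=f$. When $X$ is stratified, we speak of the {\it stratified type} if $h$ is also required to map each stratum into itself. Such an $h$ induces homeomorphisms, commuting with $\tau$, of the spaces pulled back along an arc. Nearby cycles are defined topologically, so $h$ preserves $\psi_\gamma(1_W)$ whenever it preserves $W$.

If $f|_X$ is topologically equivalent to a simplicial map, then each fiber has countably many types. Indeed, let $x$ and $x'$ lie in the same open simplex and have the same image. Translation by $x'-x$ in barycentric coordinates is defined near $x$, commutes with the map, and preserves all open simplices. If the strata are unions of open simplices, the same holds for stratified types.

\begin{lemma}\label{countable}
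Let $A$ be an analytic set, and let $\Gamma$ be a groupoid of germs of homeomorphisms of $A$ with countably many orbits. Then the constructible functions on $A$ whose germs are preserved by $\Gamma$ have only countably many restrictions to any relatively compact open set $A'\subset A$.
\end{lemma}

\begin{proof}
Call a subset invariant if its germs are preserved by $\Gamma$. Invariant sets are unions of orbits, and they are stable under closure and difference. Let $\mathcal W$ be the countable collection of irreducible components of the analytic closures of the orbits.

Let $W$ be an invariant analytic set and $W_0$ an irreducible component. By Baire's theorem some orbit meets $W_0$ in a set that lies in no proper analytic subset of $W_0$. The analytic closure of this orbit contains $W_0$ and is contained in $W$. So $W_0\in\mathcal W$. Only finitely many components of $W$ meet $A'$. Hence the invariant analytic sets have countably many traces on $A'$.

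An invariant constructible function takes finitely many values on $A'$, and its level sets are invariant and constructible. Given such a set $L_0$, put $L_{i+1}:=\ov{L_i}-L_i$. The dimensions drop, and $L_i=\ov{L_i}-L_{i+1}$. So $L_0$ is determined by the finitely many invariant analytic sets $\ov{L_i}$.
\end{proof}

Finally, we often use the following fact, to which we refer as {\it interleaving}. If $A_1\subset A_2\subset A_3\subset A_4$, and if $A_1\subset A_3$ and $A_2\subset A_4$ are weak homotopy equivalences, then so are all three consecutive inclusions.

\section{Milnor fibrations and plane sections}\label{fibrations}

In this section $X$ is equidimensional and $p\ge1$. Let $\Sigma\subset X$ be a closed analytic set containing the points at which $X$ is singular or $f|_X$ is not a submersion. Assume that $f(\Sigma)$ has measure zero. For the smallest $\Sigma$ this is automatic when $X$ is smooth, and also when the singular locus of $X$ lies in one fiber, as in \cite{GR}. Components of $X$ contained in $\Sigma$ play no role and are discarded. We apply Sct.\ \ref{arcs} with $V=X$ and $T=\C^p$. Along a good arc the fibers miss $\Sigma$, so $\psi_\gamma(\Eu_X)=\psi_\gamma(1_X)$.

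We say that $f$ is {\it Thom regular} along $X_s$ if $X_s$ has a Whitney stratification such that $A_f$ holds for $(X-\Sigma,C)$ for each stratum $C$. Let $x\in X_s$ and put $\Delta_\epsilon:=f(\Sigma\cap B_\epsilon(x))$. We say that $f$ has a {\it Milnor fibration at $x$} if for arbitrarily small $\epsilon$ there is an open ball $D$ about $s$ such that
$$f\colon B_\epsilon(x)\cap X\cap f^{-1}(D-\Delta_\epsilon)\to D-\Delta_\epsilon$$
is a locally trivial fibration. The compact set $\Delta_\epsilon$ lies in a countable union of complex submanifolds of positive codimension, so $D-\Delta_\epsilon$ is connected and dense in $D$. Thus a Milnor fibration at $x$ implies the following numerical condition at $x$.

\begin{itemize}
\item[(E)] For arbitrarily small $\epsilon$, the number $\chi(B_\epsilon(x)\cap X_t)$ is the same for all $t$ in a dense subset of a neighborhood of $s$.
\end{itemize}

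\begin{lemma}\label{E}
If {\rm(E)} holds at $x$, then $\psi_\gamma(1_X)(x)$ is the same for all arcs at $s$ that are good near $x$.
\end{lemma}

\begin{proof}
Given two such arcs, take an $\epsilon$ from (E) that is small enough for both. Let $\gamma$ be either one, and let $\tau\ne0$ be small. Then $X_{\gamma(\tau)}$ misses $\Sigma\cap B_\epsilon(x)$, and it is transversal to the boundary sphere by Lemma \ref{spheres}. By Ehresmann's theorem $\chi(B_\epsilon(x)\cap X_t)$ is constant for $t$ near $\gamma(\tau)$. So it equals the number in (E).
\end{proof}

\begin{theorem}\label{milnor}
The following are equivalent.
\begin{itemize}
\item[(i)] The map $f$ is Thom regular along $X_s$.
\item[(ii)] $\dim\Lambda_s\le m$.
\item[(iii)] The map $f$ has a Milnor fibration at every point of $X_s$.
\item[(iv)] Condition {\rm(E)} holds at every point of $X_s$.
\end{itemize}
These conditions hold if $X_s$ has only countably many types, and in particular if $f|_X$ is triangulable. They are invariant under homeomorphisms of source and target, within the class of maps of this section.
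\end{theorem}

\begin{proof}
Condition (i) says that $\Lambda_s$ lies in the union of the conormal bundles of the strata, so it implies (ii). The converse follows from Prop.\ \ref{cover} (iii) and Whitney A, as in the proof of Lemma \ref{spheres}. That lemma and Ehresmann's theorem for manifolds with boundary show that (ii) implies (iii). We saw that (iii) implies (iv). Lemma \ref{E} and Prop.\ \ref{cover} (ii) show that (iv) implies (ii).

If there are countably many types, apply Lemma \ref{countable} to $A=X_s\cap U'$ and the functions $\psi_\gamma(1_X)$ with $\gamma$ good on $U'$. Then apply Prop.\ \ref{cover} (ii).

It remains to prove invariance. Let $f'\circ h=k\circ f$, where $h\colon X\to X'$ is a homeomorphism and $k$ is a homeomorphism between open sets of $\C^p$. Assume $f'$ is Thom regular along $X'_{k(s)}$. Let $x\in X_s$ and let $\gamma$ be good near $x$. Choose small balls $B_1,B_2$ about $x$ and $B_1',B_2'$ about $h(x)$ with
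$$X'\cap B_2'\subset h(X\cap B_2)\subset X'\cap B_1'\subset h(X\cap B_1).$$
Let $\tau\ne 0$ be small. By Lemma \ref{spheres} and compactness, for $t$ close to $\gamma(\tau)$ the inclusion $B_2\cap X_t\subset B_1\cap X_t$ is a homotopy equivalence, and both spaces have Euler characteristic $\psi_\gamma(1_X)(x)$. Choose such a $t$ with $k(t)$ outside the nowhere dense set $f'(\Sigma'\cap B_1')$. Then $B_2'\cap X'_{k(t)}\subset B_1'\cap X'_{k(t)}$ is also a homotopy equivalence.

By interleaving, $\psi_\gamma(1_X)(x)$ is the Euler characteristic of the Milnor fiber of $f'$ at $h(x)$. This does not depend on $\gamma$, so (ii) holds by Prop.\ \ref{cover} (ii).
\end{proof}

The next example shows that a Milnor fibration at one point does not give Thom regularity near that point.

\begin{exa}
Let $f(M,v)=Mv$, where $M=(a_{ij})$ is a $2\times2$ matrix and $v\in\C^2$. The only critical value is $0$. At a critical point of $|M|^2+|v|^2$ on the fiber over $t\ne0$ we have $M=\lambda v^*$ and $v=M^*\lambda$ for some $\lambda\in\C^2$. This forces $|M|^2+|v|^2=2|t|$. So the sphere of radius $\epsilon$ is transversal to the fibers with $0<|t|<\epsilon^2/2$, and $f$ has a Milnor fibration at the origin.

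Now consider a point with $v=0$ and $M=\mathrm{diag}(a,0)$, where $a\neq0$. The functions $y=a_{11}v_1+a_{12}v_2$, $u=a_{21}/a_{11}$, $w=\det M/a_{11}$ and $v_2$ are part of a coordinate system there, and $f=(y,\,uy+wv_2)$. Along the arc $(0,\tau)$ the Milnor fiber is given by $wv_2=\tau$ and has Euler characteristic $0$. Along $(\tau,0)$ it is given by $\tau u+wv_2=0$ and is contractible. So (E) fails at points arbitrarily close to the origin.
\end{exa}

Plane sections supply the missing information. Assume $0\in X$ and $f(0)=0$, and put $d:=\dim X-p$. For almost every linear subspace $H\subset\C^m$ of codimension $j\le d$, the section $X\cap H$ again satisfies the assumptions of this section. This follows from Sard's theorem, because off the origin $H$ is transversal to $X-\Sigma$ and to the strata of $\Sigma$.

\begin{theorem}\label{sections}
The map $f$ is Thom regular along $X_0$ near the origin if and only if, for $j=0,\dots,d$ and almost every linear subspace $H$ of codimension $j$, the restriction of $f$ to $X\cap H$ satisfies {\rm(E)} at the origin. The same holds with {\rm(E)} replaced by the existence of a Milnor fibration at the origin.
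\end{theorem}

\begin{proof}
Write $\Lambda:=\Lambda_0$. Denote by $T^*_{f|H}$ and $\Lambda^H$ the corresponding subsets of $T^*H$ for the section. Put $\rho(x,\xi):=(x,\xi|_H)$ for $x\in H$.

Suppose $f$ is Thom regular. Refine the stratification of $X_0$ so that the origin is a stratum, and take $H$ transversal to the other strata $C$. At a point $x\in C\cap H$ no nonzero covector of $\Lambda$ vanishes on $H$. So for covectors of $T_f^*$ based near $x$ we have $|\xi|\le K\,|\xi|_H|$ for some constant $K$. Hence the fiber of $\Lambda^H$ over $x$ lies in $\rho(\Lambda)$, and so in the conormal bundle of $C\cap H$. Thus the section is Thom regular. By Thm.\ \ref{milnor} it has a Milnor fibration, and satisfies (E), at the origin.

For the converse we use induction on $d$. Shrink $U$ so that every component of $X$ contains the origin. For a linear form $l$ put $H:=\ker l$ and
$$P:=\{x:(x,dl)\in T_f^*\}.$$
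Off $\Sigma$ this is the set of critical points of $l$ on the fibers of $f$. If $d=0$, then $P=X$. Applying Sard's theorem to the projection $T_f^*\to(\C^m)^*$, we may choose $l$ so that $P$ is empty or of pure dimension $p$, the set $P-\Sigma$ is dense in $P$, and $dl$ is a regular value of the projection over $X-\Sigma$.

The function $\xi(x)$ vanishes on no component of $T_f^*$. Otherwise the position vector would be tangent to the fibers on a component of $X$, and $f$ would be zero there. The set $P\cap H$ is the fiber over $dl$ of the hypersurface $\xi(x)=0$ in $T_f^*$. So we may also assume
\begin{equation}\label{PH}
\dim(P\cap H)\le p-1.
\end{equation}
If $d\ge1$, then by Fubini's theorem almost every section $X\cap H$ satisfies the hypothesis. By induction we may assume that $\dim\Lambda^H\le m-1$ near the origin.

\smallskip
{\it Step 1. If $d\ge1$, then the origin is the only possible point of $P_0\cap H$ near $0$.}
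Let $\Theta$ be the part of $T_f^*$ over $H-\{0\}$. It has pure dimension $m+p-1$. For almost every $l$ its part over $\Sigma$ has smaller dimension. By (\ref{PH}) its part over $P-\Sigma$ has dimension at most $(p-1)+(m-d)$, which is also smaller. At all remaining points $H$ is transversal to the fiber of $f$. Taking closures we get
\begin{equation}\label{rho}
\rho(\Theta)\subset T^*_{f|H}.
\end{equation}

Let $x\in P\cap H$ with $x\ne0$. Fix a vector $e$ with $l(e)=1$. The set $\Theta\cap\{\xi(e)=1\}$ has pure dimension $m+p-2$. The map $\xi\mapsto\xi|_H$ sends it to $H^*\cong\C^{m-1}$, and the fiber over $0$ is $P\cap H$. By (\ref{PH}) and Remmert's open mapping theorem, this map is open at $(x,dl)$. Because $T^*_{f|H}$ is closed and conic, (\ref{rho}) shows that it contains $\{x\}\times H^*$. Since $\dim\Lambda^H\le m-1$, there are only finitely many such $x$ in $X_0$ near the origin.

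It follows that $(f,l)$ is finite on $P$ near the origin. But $l$ is locally constant on $P_t-\Sigma$, so this set is discrete. Hence $f|_P$ is a local isomorphism off a nowhere dense analytic set $R$. The last statement is also true when $d=0$.

Enlarge $\Sigma$ by $R\cup(P\cap H)$. Its image still has measure zero. Now an arc $\gamma$ that is good near the origin is also good for the section, and for $d\ge1$ the critical points of $l$ on $X_{\gamma(\tau)}$ are nondegenerate. Let $n(\gamma)$ be the number of points of $P_{\gamma(\tau)}$ that tend to the origin as $\tau\to0$.

\smallskip
{\it Step 2. The number $n(\gamma)$ does not depend on $\gamma$.}
If $d=0$, then $n(\gamma)=\psi_\gamma(1_X)(0)$, and Lemma \ref{E} applies. If $d\geq1$, then by the same lemma it is enough to prove the L\^e--Greuel type formula
\begin{equation}\label{LG}
\psi_\gamma(1_X)(0)=\psi_\gamma(1_{X\cap H})(0)+(-1)^d\,n(\gamma).
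\end{equation}

Let $x\in X_0\cap H$ be nonzero and close to the origin. We claim that no nontrivial combination $a\ov x+c\,dl$ lies in the fiber of $\Lambda$ over $x$. For $a=0$ this is Step 1. For $a\ne0$ it follows from (\ref{rho}) and Lemma \ref{spheres} for the section. So, given small $\epsilon'<\epsilon$, the fibers of $(f,l)$ on $X-\Sigma$ over small values are smooth in the shell $\epsilon'\le|x|\le\epsilon$ and transversal to the spheres there.

The points of $P_{\gamma(\tau)}$ trace out an analytic curve as $\tau$ varies. So for small $\epsilon$ all those in $B_\epsilon(0)$ tend to the origin. For $|\tau|\ll\eta\ll\epsilon$ put
$$F_{\epsilon,\eta}:=B_\epsilon(0)\cap\{|l|\le\eta\}\cap X_{\gamma(\tau)}.$$
The function $l$ maps this set properly to a disc. It is a submersion along the sphere, it has $n(\gamma)$ nondegenerate critical points, and $0$ is a regular value. Therefore $\chi(F_{\epsilon,\eta})$ is the right-hand side of (\ref{LG}).

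For small $\tau$ the inclusion between two such sets is a homotopy equivalence. Indeed, we can first shrink $\eta$, crossing no critical value of $l$, and then shrink $\epsilon$ along the fibers of $l$, using the transversality above. Interleaving these sets with balls gives $\chi(F_{\epsilon,\eta})=\psi_\gamma(1_X)(0)$. This proves (\ref{LG}).

\smallskip
{\it Step 3. The set $P_0$ is finite near the origin.}
Let $n$ be the common value of $n(\gamma)$. Let $A^\circ$ be the set of $(n+1)$-tuples of distinct points of $P-\Sigma$ with the same image under $f$. Its closure $A$ in $P^{n+1}$ is analytic, and $A^\circ\to\C^p$ is a local isomorphism.

Let $x\in P_0$ be nonzero and close to the origin. By Lemma \ref{selection} applied to $P$, there is a good arc along which a point of $P$ tends to $x$. Along this arc $n$ other points tend to the origin. So $(x,0,\dots,0)\in A$. If such $x$ accumulate at the origin, then $(0,\dots,0)\in A$. Lemma \ref{selection} applied to $A$ then gives a good arc with $n(\gamma)\ge n+1$, a contradiction.

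\smallskip
{\it Step 4. We have $\dim\Lambda\le m$ near the origin.}
If $d=0$, then $\Lambda=P_0\times(\C^m)^*$ and we are done. Let $d\ge1$, and suppose a component $\Lambda'$ of $\Lambda$ has dimension at least $m+1$ and meets the fiber over the origin. It is conic, so it contains $(0,0)$.

If $(0,dl)\in\Lambda'$, then the $m$ equations $\xi=dl$ cut out a set of positive dimension at that point, contrary to Step 3. Otherwise $\rho$ is finite at $(0,0)$ on $\Lambda'\cap\{x\in H\}$, which has dimension at least $m$. But by (\ref{rho}) the image lies in $\Lambda^H\cup(\{0\}\times H^*)$, which has dimension $m-1$. This contradiction and Thm.\ \ref{milnor} complete the proof.
\end{proof}

\section{The $A_f$ condition and the main result}

Now let $f(X)\subset S$, where $S$ is a closed analytic subset of an open set of $\C^p$. Assume $f\colon X\to S$ is a {\it Whitney stratified map}. This means that $X$ and $S$ carry complex analytic Whitney stratifications with connected strata, and each stratum $Z$ of $X$ is mapped submersively into a stratum $T(Z)$ of $S$. We do not assume that $f$ is proper.

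Each fiber $X_s$ is a transversal section of the preimage of the stratum through $s$. So the connected components of the manifolds $Y_s$, with $Y$ a stratum of $X$, form a Whitney stratification of $X_s$. We call them the strata of $X_s$.

For a stratum $Z$ we apply Sct.\ \ref{arcs} with $V=\ov Z$, $T=T(Z)$ and $\Sigma=\ov Z-f^{-1}(T)$. All arcs are good on $U$. Write $\Lambda_s(Z)$ for the part of $T_f^*(Z)$ over $X_s$.

\begin{theorem}\label{main}
For a Whitney stratified map $f\colon X\to S$ the following are equivalent.
\begin{itemize}
\item[(i)] The $A_f$ condition holds for all pairs of strata.
\item[(ii)] No stratum blows up: $\dim\Lambda_s(Z)\le m$ for all $Z$ and $s$.
\item[(iii)] For each stratum $Z$, each $x\in\ov Z$ and arbitrarily small $\epsilon$, there is a neighborhood $D$ of $f(x)$ such that
$$f\colon B_\epsilon(x)\cap\ov Z\cap f^{-1}(T(Z)\cap D)\to T(Z)\cap D$$
is a locally trivial fibration, possibly with empty fibers.
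\item[(iv)] For each stratum $Z$, each $x\in\ov Z$ and arbitrarily small $\epsilon$, there is a neighborhood $D$ of $f(x)$ such that $\chi(B_\epsilon(x)\cap\ov Z\cap f^{-1}(t))$ is locally constant for $t\in T(Z)\cap D$.
\item[(v)] The stratified type is constant along each stratum of each fiber.
\item[(vi)] Each fiber has only countably many stratified types.
\end{itemize}
\end{theorem}

\begin{proof}
We prove (i)$\Rightarrow$(v)$\Rightarrow$(vi)$\Rightarrow$(ii)$\Rightarrow$(i) and (ii)$\Rightarrow$(iii)$\Rightarrow$(iv)$\Rightarrow$(ii).

Fix a stratum $Z$, put $T:=T(Z)$ and $A:=\ov Z\cap f^{-1}(T)$, and let $s\in\ov T$. The set $A$ is a union of strata. The function $\Eu_{\ov Z}$ is constant on strata, so it is a locally finite combination of the functions $1_{\ov{Z'}}$ for strata $Z'\subset\ov Z$. If $Z'\not\subset A$, then $\ov{Z'}$ misses $f^{-1}(T)$. Hence there are integers $c_{Z'}$ such that for every arc $\gamma$ at $s$ in $\ov T$
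\begin{equation}\label{sum}
\psi_\gamma(\Eu_{\ov Z})=\sum_{Z'\subset A}c_{Z'}\,\psi_\gamma(1_{\ov{Z'}}).
\end{equation}
Let $D_\delta$ be the open ball of radius $\delta$ about $s$. By the local conic structure of $\ov T$, there is $\delta_0$ such that $T\cap D_{\delta'}\subset T\cap D_\delta$ is a homotopy equivalence for $0<\delta'\le\delta\le\delta_0$. These sets have finitely many components.

\smallskip
(i)$\Rightarrow$(v). This is the local form of the second isotopy lemma. Let $y$ lie in the stratum $Y$, and choose a linear map $v\colon\C^m\to\C^k$ that is a local isomorphism on $Y_{f(y)}$ at $y$. By $A_f$, near $y$ the map $v$ is a submersion on the fibers of $f$ in every stratum. So $(f,v)\colon X\to S\times\C^k$ is a Whitney stratified map near $y$. It is a Thom map, since the tangent spaces to its fibers, and their limits, are cut out transversally by $\ker dv$ from those of $f$.

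The constant vector fields along $\C^k$ are controlled for a product system of tubes on $S\times\C^k$. By Sct.\ 11 in \cite{Mather} (see also Ch.\ II in \cite{GWPL}) they lift to stratified vector fields with continuous local flows. These flows preserve $f$ and the strata, and their composites move $y$ to every nearby point of $Y_{f(y)}$.

\smallskip
(v)$\Rightarrow$(vi). A fiber has countably many strata.

\smallskip
(vi)$\Rightarrow$(ii). By (\ref{sum}), the functions $\psi_\gamma(\Eu_{\ov Z})$, extended by zero to $X_s$, are preserved by all germs of homeomorphisms that commute with $f$ and preserve the strata. Apply Lemma \ref{countable} and Prop.\ \ref{cover} (ii).

\smallskip
(ii)$\Rightarrow$(iii). Let $x\in\ov Z\cap X_s$. Take $\epsilon_0$ from Lemma \ref{spheres}, small enough for all strata of $A$ near $x$. Call
$$N_{\epsilon,\delta}(x):=B_\epsilon(x)\cap f^{-1}(D_\delta)$$
a {\it tube} at $x$ if $\epsilon\le\epsilon_0$, $\delta\le\delta_0$, and the sphere of radius $\epsilon$ is transversal to $Z'_t$ for every stratum $Z'\subset A$ and every $t\in T\cap D_\delta$. For each $\epsilon\le\epsilon_0$, all small $\delta$ give tubes. For a tube, the map
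\begin{equation}\label{tube}
f\colon A\cap N_{\epsilon,\delta}(x)\to T\cap D_\delta
\end{equation}
is proper, and it is a submersion on the interior and boundary pieces of each stratum. By the first isotopy lemma it is a locally trivial fibration.

\smallskip
(iii)$\Rightarrow$(iv). This is clear.

\smallskip
(iv)$\Rightarrow$(ii). Suppose the arcs $\gamma$ and $\gamma'$ at $s$ lie in the same component of $T\cap D_{\delta_0}$. Then they lie in the same component of $T\cap D_\delta$ for every $\delta\le\delta_0$. Given $Z'\subset A$ and $x\in\ov{Z'}\cap X_s$, take an $\epsilon$ from (iv) that is small enough for both arcs. We get $\psi_\gamma(1_{\ov{Z'}})(x)=\psi_{\gamma'}(1_{\ov{Z'}})(x)$. By (\ref{sum}) there are only finitely many functions $\psi_\gamma(\Eu_{\ov Z})$. Apply Prop.\ \ref{cover} (ii).

\smallskip
(ii)$\Rightarrow$(i). We first show that for each arc $\gamma$ at $s$, the function $\psi_\gamma(1_{\ov Z})$ is constant on the strata of $X_s$. The idea is to compare the total spaces of the fibrations (\ref{tube}), which are controlled by the Whitney conditions alone.

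We claim that for two nested tubes at $x$, the inclusion $A\cap N_{\epsilon',\delta'}(x)\subset A\cap N_{\epsilon,\delta}(x)$ is a weak homotopy equivalence. Shrinking $\delta$ pulls back (\ref{tube}) along a homotopy equivalence of bases. So we may assume that $\delta=\delta'$, and that $\delta$ is so small that all spheres with radius in $[\epsilon',\epsilon]$ are transversal to the strata of the fibers $A_t$. By the first isotopy lemma applied to the distance from $x$, the inclusion is then a homotopy equivalence on each fiber. This proves the claim. It also shows that the fiber of (\ref{tube}) over $\gamma(\tau)$ has Euler characteristic $\psi_\gamma(1_{\ov Z})(x)$ for small $\tau\ne0$.

Let $Y$ be the stratum through $x$. By the Thom--Mather theorem \cite{Mather}, the point $x$ has arbitrarily small neighborhoods $N$ in $X$ that are stratified homeomorphic to the product of a ball in $Y$ with a cone. Take $N$ inside a tube $N_{\epsilon,\delta}(x)$. Each point $x'\in Y\cap N$ has a fundamental system of neighborhoods $N'\subset N$, the products of smaller balls and smaller cones. For all of these, $A\cap N'\subset A\cap N$ is a homotopy equivalence.

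Let $x'\in Y_s\cap N$. Choose a tube $N_{\epsilon',\delta'}(x')$ whose trace on $X$ lies in $N$, with $\delta'\le\delta$. Choose $N'$ inside that tube. Consider
$$A\cap N'\ \subset\ A\cap N_{\epsilon',\delta'}(x')\ \subset\ A\cap N\ \subset\ A\cap N_{\epsilon,\delta}(x).$$
By the claim and interleaving at $x'$, the first inclusion is a weak homotopy equivalence. By the same argument at $x$, so is the third. The composite of the first two is one as well. Therefore
$$A\cap N_{\epsilon',\delta'}(x')\subset A\cap N_{\epsilon,\delta}(x)$$
is a weak homotopy equivalence. It is a map of fibrations covering the homotopy equivalence $T\cap D_{\delta'}\subset T\cap D_\delta$. Hence it is a weak homotopy equivalence on the fibers, and $\psi_\gamma(1_{\ov Z})$ has the same value at $x$ and $x'$.

The same argument applies to every stratum $Z'\subset A$. By (\ref{sum}), the function $\psi_\gamma(\Eu_{\ov Z})$ is constant on the strata $C$ of $X_s$. Each function $\Eu_{\ov C}$ is constant on these strata, equals $1$ on $C$, and vanishes off $\ov C$. By descending induction on dimension, $\psi_\gamma(\Eu_{\ov Z})$ is a locally finite combination of the $\Eu_{\ov C}$.

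Comparing with (\ref{spec}), we see that each $W_i$ is the closure of a stratum of $X_s$. By Whitney A, the set $\Lambda_\gamma$ lies in the union of the conormal bundles of the strata of $X_s$. By Prop.\ \ref{cover} (i), so does $\Lambda_s(Z)$. This is the $A_f$ condition for all pairs $(Z,Y)$ at the points of $X_s$.
\end{proof}

When $\dim S=1$, condition (ii) is automatic. Indeed, $T_f^*(Z)$ is irreducible of dimension $m+\dim T(Z)$, and $\Lambda_s(Z)$ is a proper subset when $\dim T(Z)=1$. So we recover the theorem of \cite{Par, BMM} that the Whitney conditions imply $A_f$ for functions.

\begin{cor}\label{cons}
Let $f\colon X\to S$ be a Whitney stratified map. In each of the following cases $f$ is a Thom map for the given stratifications.
\begin{itemize}
\item[(i)] It is equivalent to a complex analytic Thom map by homeomorphisms of source and target that take strata to strata.
\item[(ii)] It has a triangulation in which the strata of $X$ are unions of open simplices.
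\item[(iii)] It is a Thom map for some finer Whitney stratifications.
\end{itemize}
\end{cor}

\begin{proof}
In the first two cases, condition (vi) of Thm.\ \ref{main} holds. In the third, each stratum $Z$ contains a dense open stratum of the finer stratification, with the same relative conormal space. So condition (ii) of the theorem holds.
\end{proof}

By the third case, refining a Whitney stratification never helps to achieve the $A_f$ condition. Our last example shows that the strata cannot be ignored in the first case. It also shows that Thom regularity in Thm.\ \ref{milnor} cannot be strengthened to the existence of Whitney stratifications that make $f$ a Thom map.

\begin{exa}
Let $g_t(z)=z_3^5+tz_2^6z_3+z_2^7z_1+z_1^{15}$. For small $t$ these are isolated singularities, homogeneous for the weights $(1,2,3)$, so the family of functions is topologically trivial \cite{DG}. Its zero set is not Whitney regular along the $t$-axis at the origin \cite{BS}. Define $f\colon(\C^6,0)\to(\C^3,0)$ by
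$$f(z,v,a,b)=(g_{b-av}(z),\,a,\,b).$$
A homeomorphism of the source turns $f$ into the Thom map $(g_0(z),a,b)$. So $f$ is Thom regular and has Milnor fibrations at all points near the origin.

Take any Whitney stratification of $f$ near the origin. Put $L:=\{z=0\}$ and $Q:=L\cap\{b=av\}$, and let $w$ be the first coordinate on the target. At the points of $L$ both $f$ and $f|_L$ have rank $2$. So the general points of $L$ are mapped into a stratum $T$ that is open in $\{w=0\}$. A general point $q$ of $Q$ also lies over $T$. Thus near $q$ the hypersurface $G:=\{g_{b-av}(z)=0\}$ is a union of strata.

Let $Y$ be the stratum through $q$. Near $q$ it contains $Q$, and by equimultiplicity along Whitney strata it lies in the singular locus $L$ of $G$. It is not open in $L$, because $G$ is not Whitney regular along $L$ at $q$. Hence $\ov Y=Q$. The fibers of $f|_Y$ are points, so $T^*_f(Y)=Q\times(\C^6)^*$. Since $Q_0$ is the $v$-axis, $\Lambda_0(Y)$ has dimension $7$. By Thm.\ \ref{main}, no Whitney stratification makes $f$ a Thom map near the origin.
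\end{exa}

\end{document}
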